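\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\ii}{{\rm i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bZ}{\mathbf Z}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Sharp growth of Sobolev norms]{Sharp Growth of Sobolev Norms at Every Parameter for the 1-d Quantum Harmonic Oscillator with Polynomial Quasi-periodic Perturbation}
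\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the growth of Sobolev norms, at every value of the parameter, for the one-dimensional quantum harmonic oscillator with a small time quasi-periodic perturbation of degree $2$ in $(x,-\ii\partial_x)$. The optimal growth exponent is an explicit function of the rotation number and of the width of analyticity. The classification extends to all subcritical perturbations, of any size and with any number of Diophantine frequencies, which we show to be almost reducible. For arbitrary perturbations we obtain a dichotomy at almost every parameter.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the long-time behavior of solutions to
\begin{equation}\label{eq}
\ii\partial_t u=\frac{\nu(E)}{2}H_0u+W(E,\omega t,x,-\ii\partial_x)u,\qquad x\in\R,
\end{equation}
in the following setting.
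\begin{itemize}
\item $H_0=-\partial_x^2+x^2$, the parameter $E$ lies in an interval $\mathcal I$, and $\nu(E)\in\R$.
\item $\omega\in\R^d$ is Diophantine: for some $\gamma>0$ and $\tau\ge1$, with $|k|=\sum|k_j|$,
$$|\la k,\omega\ra|\ge\gamma|k|^{-\tau},\qquad k\in\Z^d\setminus\{0\}.$$
\item $W$ is the Weyl quantization of
$$\tfrac12(a_{20}x^2+2a_{11}x\xi+a_{02}\xi^2)+b_1x+b_2\xi+b_0 .$$
The coefficients are real functions of $E$ and $\theta\in\T^d=(\R/2\pi\Z)^d$, with bounded holomorphic extensions to the strip $|\Im\theta|_\infty<r$.
\end{itemize}
We write $|f|_h$ for the supremum of $\|f\|$ on $|\Im\theta|_\infty<h$, and $|f|_0$ for the supremum over real $\theta$. Throughout, $s>0$, the space $\CH^s$ has the norm $\|u\|_s=\|H_0^{s/2}u\|_{L^2}$, and $u(t)$ is any solution with $0\ne u(0)\in\CH^s$.

Let us review what is known. Bambusi--Gr\'ebert--Maspero--Robert \cite{BGMR} studied such equations through the exact correspondence with classical mechanics. Using Eliasson's KAM theory \cite{El}, Liang--Zhao--Zhou \cite{LZZ1} treated small quadratic $W$, and Luo--Liang--Zhao \cite{LLZ1} added the linear terms. Theorem 1.1 of \cite{LLZ1} describes the growth on a countable union $\mathcal O$ of resonant intervals, where the rate $t^{2s}$ may appear, and gives boundedness for almost every $E\notin\mathcal O$. Reducible equations in any space dimension are classified in \cite{LLZ2}, and time-decaying perturbations with prescribed growth are built in \cite{LZ}. Non-reducible equations with small $W$ \emph{and no linear terms} are the subject of \cite{LZZ2}, which proves the optimal bound $o(t^s)$ for data in $\CH^{s+2}$. Here we treat the parameters left out in \cite{LLZ1}, find the optimal exponents, and go beyond small perturbations.

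\subsection{Growth of Sobolev norms}

Let $\CQ(E,\theta,x,\xi)$ be the quadratic part of the full symbol in (\ref{eq}), and let $\Phi^t(\theta)$ be the fundamental matrix of the Hamiltonian $\CQ(E,\theta+\omega t,\cdot)$. Its Lyapunov exponent is $L=\lim t^{-1}\log|\Phi^t|_0$. Its rotation number $\rho$ is the mean angular velocity of $x-\ii\xi$. Following Avila \cite{A1}, we call $E$ \emph{subcritical} if
$$\log|\Phi^t|_h=o(t),\qquad t\to\infty,$$
for some $h\in(0,r]$. The supremum of these $h$ is denoted by $h_*$. We set
$$\delta(x)=\limsup_{|k|\to\infty}\frac{-\log|x-\la k,\omega\ra|}{|k|}\in[0,\infty]$$
and, with $h/0=\infty$,
$$\sigma(\rho,h)=\max\left\{\Big(1-\frac h{\delta(2\rho)}\Big)_+,\ \Big(1-\frac h{\delta(\rho)}\Big)_++\Big(1-\frac{2h}{\delta(\rho)}\Big)_+\right\}\in[0,2].$$

\begin{Theorem}\label{thm1}
Fix $E$. Without any smallness assumption, the following holds for $t\ge0$.
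\begin{enumerate}
\item If $\Phi$ is uniformly hyperbolic, then $\|u(t)\|_s\asymp e^{sLt}$.
\item If $E$ is subcritical and $2\rho=\la k,\omega\ra$ with $k\in\Z^d$, then $\|u(t)\|_s\asymp(1+t)^{ms}$ with $m\in\{0,1,2\}$. The value $m_0$ of $m$ for $b_1=b_2=0$ is $0$ or $1$, and
\begin{itemize}
\item if $k\notin2\Z^d$, then $m=m_0$ for all $(b_1,b_2)$;
\item if $k\in2\Z^d$, then $m=m_0+1$ for $(b_1,b_2)$ outside a proper closed subspace.
\end{itemize}
\item If $E$ is subcritical and $2\rho\notin\la\Z^d,\omega\ra$, then
\begin{gather}
\limsup_{t\to\infty}\frac{\log\|u(t)\|_s}{\log t}\le s\,\sigma(\rho,h_*),\label{expo}\\
\|u(t)\|_s=o(t^{2s}),\qquad \liminf_{t\to\infty}\|u(t)\|_s<\infty.\label{osc}
\end{gather}
If moreover $\max\{\delta(\rho),\delta(2\rho)\}<h_*$, then $\|u(t)\|_s\asymp1$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm2}
\begin{enumerate}
\item There is $\epsilon_*=\epsilon_*(\gamma,\tau,d,r)>0$ such that, if $|a_{20}|_r$, $|a_{11}|_r$, $|a_{02}|_r\le\epsilon_*$, then \emph{every} $E$ is uniformly hyperbolic or subcritical with $h_*\ge r/2$.
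\item If $\partial_E\CQ$ is continuous in $(E,\theta)$ and is a definite quadratic form, then the subcritical parameters with unbounded solutions form a set of Hausdorff dimension zero.
\end{enumerate}
\end{Theorem}

Both hypotheses hold in the setting of \cite{LLZ1}, where $\mathcal O=\{E:2\rho\in\la\Z^d,\omega\ra\}$. In that setting the results compare as follows.

\begin{center}\small
\begin{tabular}{|l|l|l|}
\hline
& Theorem 1.1 of \cite{LLZ1} & Theorems \ref{thm1} and \ref{thm2}\\ \hline
boundedness off $\mathcal O$ & outside a null set & outside a set of dimension $0$\\ \hline
remaining $E\notin\mathcal O$ & not treated & (\ref{expo}) and (\ref{osc})\\ \hline
edges, $k\in2\Z^d$ & $t^s$ or $t^{2s}$ & $t^{2s}$ for generic linear terms\\ \hline
edges, $k\notin2\Z^d$ & $t^s$ or $t^{2s}$ & always $t^s$\\ \hline
\end{tabular}
\end{center}

In particular, the genericity of the $t^{2s}$ growth asserted in the remarks of \cite{LLZ1} requires an even label $k$.

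\subsection{Perturbations of arbitrary size}

\begin{Theorem}\label{thm3}
Let $\mathcal I=\R$, $\nu(E)=E$, and let $W$ be independent of $E$ and of any size. For almost every $E$ the following holds.
\begin{enumerate}
\item $t^{-1}\log\|u(t)\|_s\to sL(E)$ as $t\to\infty$.
\item If $L(E)=0$, then $\|u(t)\|_s=O(t^{s/2+\eps})$ for all $\eps>0$. If also $b_1=b_2=0$, then $\|u(t)\|_s=O(t^\eps)$.
\item If $L(E)=0$ and $d\le2$, then $\|u(t)\|_s\asymp1$.
\end{enumerate}
\end{Theorem}

\begin{remark}
We do not prove assertion (3) for $d\ge3$. By Theorem \ref{thm2}, it would follow if almost every $E$ with $L(E)=0$ were subcritical.
\end{remark}

\subsection{Examples with optimal growth}

\begin{Theorem}\label{thm4}
Let $\epsilon>0$ and $2\rho\notin\la\Z^d,\omega\ra$. There is an equation (\ref{eq}) with $\nu=\rho$, all coefficients of $W$ smaller than $\epsilon$ in $|\cdot|_r$, rotation number $\rho$ and $h_*=r$, for which (\ref{expo}) is an equality.

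If $d\ge2$ and $0<f(t)=o(t^2)$, then for a residual set of $\rho$ one can instead obtain $\limsup\|u(t)\|_s/f(t)^s=\infty$.
\end{Theorem}

Since $\sigma(\rho,h)>0$ exactly when $\max\{\delta(\rho),\delta(2\rho)\}>h$, the threshold for boundedness is optimal as well. For linear cocycles, the transition at $\delta(2\rho)=h$ and the growth beyond it were studied in \cite{GYZ,LYZ}. The second entry of $\sigma$ is caused by the linear terms.

The main tool is Theorem \ref{AR}, a quantitative almost reducibility theorem for subcritical systems. For $d=2$, which corresponds to one-frequency cocycles, the almost reducibility of subcritical linear systems is due to Avila \cite{A2}; see also \cite{Ge,IM}. We know of no earlier proof for $d\ge3$. Ours obtains the conjugation as a Gaussian average of the flow.

Section \ref{s2} reduces the problem to a classical one. Section \ref{s3} establishes almost reducibility, and Section \ref{s4} deduces Theorems \ref{thm1} and \ref{thm2}. Theorems \ref{thm3} and \ref{thm4} are proved in Sections \ref{s5} and \ref{s6}.

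\section{Preliminaries}\label{s2}

Matrix norms are Euclidean operator norms. We write $[f]$ for the mean over the torus, $\partial_\omega=\la\omega,\partial_\theta\ra$, and $O_h(\eps)$ for a function with $|\cdot|_h\le C\eps$.

\subsection{Classical and quantum Hamiltonians}

In the variable $w=x-\ii\xi$, Hamilton's equations read $w'=\ii(\nu+q_0)w+q\bar w+p$. The analytic functions $q_0$ (real), $q$ and $p$ are evaluated at $\theta+\omega t$, and they correspond linearly and bijectively to the non-scalar coefficients of $W$. The vectors $(w,\bar w)$ and $(w,\bar w,1)$ solve the linear systems with matrices
$$A=\begin{pmatrix}\ii(\nu+q_0)&q\\ \bar q&-\ii(\nu+q_0)\end{pmatrix},\qquad \bA=\begin{pmatrix}A&b\\0&0\end{pmatrix},\quad b=\begin{pmatrix}p\\ \bar p\end{pmatrix}.$$
All entries are extended holomorphically from real $\theta$. From now on $\Phi^t(\theta)$ and $\mathbf\Phi^t(\theta)$ are the flows of $A$ and $\bA$. Put
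$$J={\rm diag}(\ii,-\ii),\qquad \Lambda=|A-\nu J|_r,\qquad G(t)=\|\mathbf\Phi^t(0)\|.$$
Then $|\Phi^t|_r\le e^{\Lambda|t|}$, and Duhamel's formula gives
\begin{equation}\label{duh}
\|\Phi^t(0)\|\le G(t)\le|\Phi^t|_0+C\int_0^t|\Phi^v|_0\,dv .
\end{equation}
For reducible systems, the next lemma is contained in \cite{LLZ2}; see also \cite{LZ}.

\begin{Lemma}\label{cq}
$\|u(t)\|_s\asymp G(t)^s$, with constants depending only on $s$ and $u(0)$.
\end{Lemma}

\begin{proof}
We use two standard facts. First, $\|u\|_s\asymp\|u\|_{L^2}+\||x|^su\|_{L^2}+\||\partial_x|^su\|_{L^2}$, see \cite{YZ}. Second, the propagator $U(t)$ and the classical affine flow $\phi^t$ satisfy $U(t)^*\ell^WU(t)=(\ell\circ\phi^t)^W$ for real affine $\ell(x,\xi)$, see \cite[Ch.~4]{Fo}. So it suffices to show $\||\ell^W|^su(0)\|_{L^2}\asymp|\ell|^s$, where $|\ell|$ is the norm of the coefficient vector.

By homogeneity let $|\ell|=1$. Then $\ell^W=e^{\ii vH_0}(\alpha x+\beta)e^{-\ii vH_0}$ with $v\in[0,\pi]$ and $\alpha^2+\beta^2=1$. The squared norm is $\int|\alpha x+\beta|^{2s}|e^{-\ii vH_0}u(0)|^2dx$. This is a positive continuous function of $(v,\alpha,\beta)$ on a compact set.
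\end{proof}

\subsection{Quasi-periodic affine systems}\label{s22}

The angle $\varphi=\arg w$ of a solution of the linear system obeys
\begin{equation}\label{ang}
\varphi'=\nu+q_0+\Im(qe^{-2\ii\varphi})=2\CQ/|w|^2 .
\end{equation}
The rotation number is continuous in $A$ \cite{JM}, and nondecreasing in the right side of (\ref{ang}).

A system is uniformly hyperbolic if some quadratic form has uniformly definite derivative along its solutions \cite{Co}. The invariant splitting is then smooth in $\theta$ \cite{JS}. The expansion rate along the unstable line is therefore a smooth function, hence a constant plus a smooth coboundary. This gives
\begin{equation}\label{uh}
\|\Phi^t(\theta)\|\asymp e^{Lt},\qquad t\ge0,\ \theta\in\T^d,
\end{equation}
for every uniformly hyperbolic system, real or complex.

A \emph{transformation} is an analytic map $\bB=\left(\begin{smallmatrix}B&y\\0&1\end{smallmatrix}\right)$ on $\T^d$ or on $2\T^d=(\R/4\pi\Z)^d$, with $B\in{\rm SU}(1,1)$ and $y_2=\bar y_1$ for real $\theta$. It conjugates $\bA$ to $\bB^{-1}(\bA\bB-\partial_\omega\bB)$. Light letters denote linear blocks. We say that $\bB$ has \emph{degree zero} if it is defined on $\T^d$ and $B_{11}$ has zero winding numbers. It then preserves $\rho$. For $k\in\Z^d$, let
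$$\eta_k=\rho-\tfrac12\la k,\omega\ra,\qquad D_k(\theta)=e^{\la k,\theta\ra J/2},\qquad \bD_k={\rm diag}(D_k,1).$$
The constant matrix $S=\left(\begin{smallmatrix}\ii a&\mu\\ \bar\mu&-\ii a\end{smallmatrix}\right)$ has rotation number $\varrho(a,\mu)={\rm sgn}(a)\sqrt{(a^2-|\mu|^2)_+}$.

A \emph{model of index $k$} is a system
\begin{equation}\label{model}
w'=\ii\big(a+\tfrac12\la k,\omega\ra\big)w+\mu e^{\ii\la k,\theta\ra}\bar w+\beta e^{\ii\la k,\theta\ra/2}
\end{equation}
with $|a|\ge|\mu|$ and $\varrho(a,\mu)=\eta_k$, and with $\beta=0$ unless $k\in2\Z^d$. Note that $|a-\eta_k|\le|\mu|$, and that $\bR={\rm diag}(\ii\rho,-\ii\rho,0)$ is a model of every index. The map $\bD_k$ conjugates (\ref{model}) to a constant $\bS$ with $S^2=-\eta_k^2$. Thus
\begin{equation}\label{exp}
e^{tS}=\cos\eta_kt+\frac{\sin\eta_kt}{\eta_k}S,\qquad \int_0^te^{vS}dv=\frac{\sin\eta_kt}{\eta_k}+\frac{1-\cos\eta_kt}{\eta_k^2}S .
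\end{equation}
As $\|S\|=|a|+|\mu|\le|\eta_k|+2|\mu|$, we get
\begin{equation}\label{expb}
\|e^{t\bS}\|\le C(1+|\mu|t_k)(1+|\beta|t_k),\qquad t_k:=\min\{|t|,|\eta_k|^{-1}\}.
\end{equation}

\begin{Lemma}\label{diag}
If $\eta_k\neq0$, then (\ref{model}) is conjugated to $\bR$ by a transformation $\bH$ of degree zero such that, for all $h\ge0$,
$$|\bH^{\pm1}|_h\le C\big(1+|\mu|e^{h|k|}/|\eta_k|\big)^2\big(1+|\beta|e^{h|k|/2}/|\eta_k|\big).$$
\end{Lemma}

\begin{proof}
Let $\zeta=\ii\mu/(a+\eta_k)$ and $K=(1-|\zeta|^2)^{-1/2}\left(\begin{smallmatrix}1&\zeta\\ \bar\zeta&1\end{smallmatrix}\right)$. Then $K^{-1}SK=\eta_kJ$. Since $1-|\zeta|^2=2\eta_k/(a+\eta_k)$, we have $|K_{12}|\le|\mu|/(2|\eta_k|)$. Take $\bH=\bD_k\left(\begin{smallmatrix}K&Ky\\0&1\end{smallmatrix}\right)\bD_k^{-1}$ with $y=-(\eta_kJ)^{-1}K^{-1}(\beta,\bar\beta)^T$.
\end{proof}

\subsection{Resonances}\label{s23}

Let $\gamma_1=20^{-\tau}\gamma/2$. A pair $(k,N)$ is \emph{admissible} if $|k|\le N/4$ and
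$$|\eta_l|\ge\gamma_1\max\{|l|,|k|\}^{-\tau}\qquad\text{for all } l\ne k,\ |l|\le N .$$
Then $(k,N')$ is also admissible for $4|k|\le N'\le N$. If $\eta_k=0$, then $(k,N)$ is admissible for all $N\ge4|k|$.

Call $l$ a \emph{resonance} if $l=0$ or $|\eta_l|<\gamma_1|l|^{-\tau}$. Distinct resonances with $|l|\le|k|$ satisfy
\begin{equation}\label{rep}
|\eta_l|\ge\tfrac\gamma2(2|k|)^{-\tau}-\gamma_1|k|^{-\tau}\ge\gamma_1(|k|/9)^{-\tau},\qquad\text{hence}\quad |k|>9|l|.
\end{equation}
So \emph{for each $R\ge1$ there is an admissible pair with $R\le N\le4R$}: take the longest resonance $k$ with $|k|\le R$, and $N=\max\{R,4|k|\}$.

\section{Almost reducibility in classical Hamiltonians}\label{s3}

\begin{Theorem}\label{AR}
Let $E$ be subcritical and $0<h<h_*$. There is $c>0$ with the following property. For each admissible $(k,N)$ with $N$ large, a transformation $\bB$ of degree zero conjugates $\bA$ to a model of index $k$ plus $O_h(e^{-cN})$, and
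$$|\bB^{\pm1}|_h\le e^{N^{1/4}},\qquad|\mu|\le e^{N^{1/4}-h|k|},\qquad|\beta|\le e^{N^{1/4}-h|k|/2}.$$
\end{Theorem}

We first improve the subexponential bound on $\Phi$. We then reduce the linear system, and finally the forcing.

\subsection{Growth in a complex strip}

For $y\in\R^d$, set $m_t(y)=\max_{x\in\T^d}\log\|\Phi^t(x+\ii y)\|$. It is nonnegative, subadditive in $t$, and convex in $y$. Let $L_y=\lim m_t(y)/t$.

\begin{Proposition}\label{boot}
There is $\vartheta=\vartheta(d,\tau)\in(0,1)$ such that the following holds. Let $0<h'<h\le r$ and $0<\alpha\le1$, and assume $\log|\Phi^t|_h\le C_0(1+t)^\alpha$ for $t\ge0$. Then
$$m_t(y)\le tL_y+C(1+t)^{\vartheta\alpha},\qquad t\ge0,\ |y|_\infty\le h',$$
where $C$ depends on $A$ only through $C_0$ and $\Lambda$.
\end{Proposition}

The proof follows the scheme of Goldstein--Schlag \cite{GS}: a large deviation estimate, then an avalanche principle. We measure deviations from the maximum and in terms of $\log|\Phi^t|_h$, so that the result can be iterated.

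\begin{proof}
Fix $y$. Write $m_t=m_t(y)$, $M_t=\log|\Phi^t|_h$ and $\kappa=d+\tau$.

\emph{Step 1.} We claim that for $0<\eps\le1$ and $n\ge2$,
\begin{equation}\label{ldt}
\log\|\Phi^t(x+\ii y)\|\ge m_t-C(\eps^{-\kappa}+\eps M_t)\log n
\end{equation}
outside a set of $x$ of normalized measure less than $1/n$. Since $m_t\le M_t$, we may assume $\eps$ small.

Orbit segments of length $C\eps^{-\kappa}$ are $\eps/2$-dense. Indeed, a bump function $g$ of width $\eps/2$ and mean $1$ has $\sum|\hat g(l)||l|^\tau\le C\eps^{-\kappa}$, so its average along such a segment is positive. By the cocycle identity, a shift of $x$ by $\omega v$ changes $\log\|\Phi^t\|$ by at most $2\Lambda|v|$. Starting from a maximum point, we can thus cover $\T^d$ by $C\eps^{-d}$ balls of radius $\eps$ whose centers $x_0$ satisfy $\log\|\Phi^t(x_0+\ii y)\|\ge m_t-C\eps^{-\kappa}$.

For a real unit vector $e$, let $f(\zeta)$ be a matrix coefficient of $\Phi^t(x_0+\ii y+\zeta e)$ between unit vectors that realizes the norm at $\zeta=0$. Convexity of $m_t(\cdot)$ gives $\log|f|\le m_t+C\eps M_t$ on $|\zeta|\le6\eps$. Cartan's estimate \cite[Lecture 11]{Le} states that if $|f|\le e^K|f(0)|$ on this disc and $0<\lambda\le1/2$, then $|f|\ge\lambda^{CK}|f(0)|$ on $[-\eps,\eps]$ outside a set of length $\lambda\eps$. In polar coordinates, the exceptional part of each ball has measure at most $C\lambda\eps^d$. Taking $\lambda=c/n$ proves (\ref{ldt}).

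\emph{Step 2.} Matrices in ${\rm SL}(2,\C)$ satisfy the Ptolemy-type inequality
\begin{equation}\label{pto}
\|XY\|\,\|YZ\|\le\|XYZ\|\,\|Y\|+\|X\|\,\|Z\|.
\end{equation}
To see this, choose unit rows $e_1,e_2$ and unit columns $v_1,v_2$ with $|e_1XYv_1|=\|XY\|$ and $|e_2YZv_2|=\|YZ\|$. The number $(e_1XYv_1)(e_2YZv_2)-(e_1XYZv_2)(e_2Yv_1)$ equals $\det(e_1X;e_2)\det(v_1,Zv_2)$, so its modulus is at most $\|X\|\|Z\|$.

Let $\Delta$ be the deviation in (\ref{ldt}) at time $2t$. We claim that
\begin{equation}\label{ap}
m_{2t}\le m_t+\Delta+\log2+m_{nt}/(n-1).
\end{equation}
Define $R$ by $2R=e^{m_{2t}-m_t-\Delta}$. We may assume $R\ge1$. By Step 1 there is $x$ such that the matrices $g_j=\Phi^t(x+(j-1)t\omega+\ii y)$ satisfy $\|g_{j+1}g_j\|\ge2Re^{m_t}$ for $1\le j<n$. Also $\|g_j\|\le e^{m_t}$. Put $\pi_j=\|g_j\cdots g_1\|$, so that $\pi_1\ge\pi_0=1$. Applied to $g_{j+1}$, $g_j$ and $g_{j-1}\cdots g_1$, inequality (\ref{pto}) gives $2R\pi_j\le\pi_{j+1}+\pi_{j-1}$. By induction $\pi_{j+1}\ge R\pi_j$. Hence $m_{nt}\ge(n-1)\log R$, which is (\ref{ap}).

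\emph{Step 3.} Let $T\ge2$ be a power of $2$. Sum (\ref{ap}) over $t=1,2,4,\dots,T/2$, with $n=T^2/t$ and $\eps=T^{-\alpha/(\kappa+1)}$. Since $\sum1/(n-1)\le1/T$, we obtain
$$\frac{m_T}T\le\frac{m_{T^2}}{T^2}+CT^{\vartheta\alpha-1},\qquad\vartheta=\frac{\kappa+1}{\kappa+2}.$$
Iterating along $T,T^2,T^4,\dots$ gives $m_T\le TL_y+CT^{\vartheta\alpha}$. Binary expansion and subadditivity extend this to all $t$.
\end{proof}

If $E$ is subcritical, then $L_y=0$ for $|y|_\infty<h_*$. Starting from $\alpha=1$ and applying the proposition finitely many times on nested strips, we get
\begin{equation}\label{str}
\log|\Phi^t|_h\le C_{h,\alpha}(1+t)^\alpha\qquad\text{for all } h<h_*,\ \alpha>0 .
\end{equation}

\subsection{Almost reducibility of the linear system}

\begin{Proposition}\label{gauss}
Let $0<h_0\le h\le r$. There are $C$ and $N_*$, depending only on $\gamma,\tau,d,r,h_0$ and an upper bound for $\Lambda$, with the following property. Let $N\ge N_*$, $M=N^{1/10}$ and $T=N^{3\tau+2}$. Assume that $\Phi$ is not uniformly hyperbolic and that
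\begin{equation}\label{hyp}
|\Phi^t|_h\le e^M,\qquad0\le t\le T^2 .
\end{equation}
Then some $B$ of degree zero conjugates $A$ to the linear part of a model of some index $k$ plus $O_{h-1/N}(e^{-N})$, with $|B|_{h-1/N}\le e^{CM}$ and $|\mu|\le e^{CM-h|k|}$.
\end{Proposition}

Almost constant determinants of approximate Bloch waves are used in \cite{AJ}, where the waves come from Aubry duality. Here they come from time averages.

\begin{proof}
By (\ref{hyp}), $|\Phi^t|_h\le e^{M+|t|/T}$ for all $t\in\R$. Let $\chi(t)=e^{-t^2/T^2}$. For $\lambda\in\R$ and $\psi\in\{\chi,\chi'\}$, define
$$Q_\psi(\theta)=\int_\R\psi(t)\,\Phi^t(\theta)^{-1}e^{\lambda tJ}dt,\qquad Q=Q_\chi .$$
For real $\theta$ these matrices have the form $\left(\begin{smallmatrix}z_1&z_2\\ \bar z_2&\bar z_1\end{smallmatrix}\right)$, and $|Q|_h\le CTe^M$. The cocycle identity gives $\partial_t(\Phi^t)^{-1}=(\partial_\omega-A)(\Phi^t)^{-1}$. Integrating by parts,
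\begin{equation}\label{Q}
AQ-\partial_\omega Q=\lambda QJ+Q_{\chi'}.
\end{equation}
The adjugate $Q^\#$ of a $2\times2$ matrix is linear in $Q$, so
\begin{equation}\label{QQ}
Q^\#Q_\psi=\iint\chi(t+v)\psi(t)\,e^{-\lambda(t+v)J}\,\Phi^v(\theta+\omega t)\,e^{\lambda tJ}\,dt\,dv .
\end{equation}

\emph{Step 1: one Fourier mode survives in each entry.} From $\chi(t+v)\chi(t)=e^{-v^2/2T^2}e^{-2(t+v/2)^2/T^2}$ we get
$$\Big|\int\chi(t+v)\psi(t)e^{\ii\zeta t}dt\Big|\le CT\,e^{-v^2/4T^2-T^2\zeta^2/16},\qquad\zeta\in\R.$$
So the $n$-th Fourier coefficient of an entry of (\ref{QQ}) is at most
\begin{equation}\label{four}
CT^2e^{M-h|n|-T^2\zeta^2/16}.
\end{equation}
Here $\zeta=\la n,\omega\ra$ for the entry $(1,1)$, and $\zeta=\la n,\omega\ra-2\lambda$ for the entry $(1,2)$.

Let $k$ minimize $|\la n,\omega\ra-2\lambda|$ over $|n|\le N^3$. Except for $n=0$ in the first entry and $n=k$ in the second, all $|n|\le N^3$ have $|\zeta|\ge\frac\gamma2(2N^3)^{-\tau}$, hence $T^2\zeta^2\ge cN^4$. The modes $|n|>N^3$ gain a factor $e^{-|n|/N}$ on the strip of width $h-1/N$. Thus, up to $O_{h-1/N}(e^{-N^2/2})$, the first entry is constant and the second is a multiple of $e^{\ii\la k,\theta\ra}$. In particular $\det Q$ equals its mean $\Delta(\lambda)\in\R$ up to this error.

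\emph{Step 2: choice of $\lambda$.} By (\ref{QQ}),
$$\Delta(\lambda)=\sqrt{\pi/2}\;T\int e^{-\ii\lambda v}g(v)\,dv,\qquad g(v)=e^{-v^2/2T^2}[\Phi^v_{11}].$$
We have $\|(e^{-\ii\nu v}g)'\|_{L^2}\le CT^{1/2}e^M$. By Plancherel and Cauchy--Schwarz,
$$\int_{|\lambda-\nu|>R}|\Delta|\le CT^{3/2}e^MR^{-1/2}=T\qquad\text{for } R=C^2Te^{2M}.$$
Since $g(0)=1$, Fourier inversion gives $\int\Delta\ge2T$. Hence we can fix $\lambda$ with $\Delta(\lambda)\ge ce^{-2M}$.

Now $B=Q/\sqrt{\det Q}$ is analytic, takes values in ${\rm SU}(1,1)$ on $\T^d$, and satisfies $|B|_{h-1/N}\le e^{CM}$. By (\ref{Q}), it conjugates $A$ to the traceless part of $\lambda J+Q^\#Q_{\chi'}/\det Q$. By Step 1, this has the form (\ref{model}) with $\beta=0$ and some real $a$, up to $O_{h-1/N}(e^{-N^2/3})$. By (\ref{four}), $|\mu|\le e^{CM-h|k|}$.

\emph{Step 3: the degree.} Let $l\in\Z^d$ be the vector of winding numbers of $B_{11}$. On the $j$-th coordinate circle, the real-analytic function $\Re(B_{11}/B_{11}(0))$ has at least $2|l_j|$ zeros. It equals $1$ at $0$, and its extension is bounded by $e^{CM}$ on a strip of width $h_0/2$. Jensen's formula gives $|l|\le CM$. Replace $B$ by $BD_{-2l}$ and $k$ by $k+2l$. The degree becomes zero, the form of the system is preserved, and all bounds change by a factor $e^{CM}$.

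\emph{Step 4: adjustment of $a$.} Let $\eps=e^{-N}$. After conjugation by $D_k$ we have $w'=\ii(a+f_1)w+(\mu+f_2)\bar w$, with $|f_1|_0+|f_2|_0\le\eps$ and rotation number $\eta_k$. By (\ref{ang}),
$$\varrho(a-\eps,\mu)\le\eta_k\le\varrho(a+\eps,\mu).$$
Moreover $\frac d{dt}\Re(\bar\mu w^2)\ge2|\mu|(|\mu|-|a|-\eps)|w|^2$. The system is not uniformly hyperbolic, so $|a|+\eps\ge|\mu|$. Hence there is $a'$ with $|a'-a|\le\eps$, $|a'|\ge|\mu|$ and $\varrho(a',\mu)=\eta_k$. Replace $a$ by $a'$.
\end{proof}

\subsection{The forcing term -- Proof of Theorem \ref{AR}}

Fix $h<h_1<h_2<h_*$. By (\ref{str}), Proposition \ref{gauss} applies on the strip $h_2$ for all large $N$. It yields a linear model of some index $l$. Suppose $l\ne k$. If $|l|>N$, this model is $\rho J+O_{h_1}(e^{-cN})$. If $|l|\le N$, then $|\eta_l|\ge\gamma_1N^{-\tau}$, and Lemma \ref{diag} conjugates it to $\rho J$ at the cost of a factor $e^{CM}$. So in all cases we reach a linear model of index $k$, with error $O_{h_1}(e^{-cN})$, $|B|_{h_1}\le e^{CM}$ and $|\mu|\le e^{CM-h_1|k|}$.

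The first component of the new forcing $B^{-1}b$ has Fourier coefficients $|p_n|\le e^{CM-h_1|n|}$. Let $\zeta_n=\la n-k/2,\omega\ra$, so that $\eta_k^2-\zeta_n^2=\eta_{2n}\eta_{2k-2n}$. Define
$$y=\sum_{|n|\le N/4,\ 2n\ne k}\frac{\ii(\zeta_n+a)p_ne^{\ii\la n,\theta\ra}+\mu\bar p_ne^{\ii\la k-n,\theta\ra}}{\eta_{2n}\,\eta_{2k-2n}}.$$
Using $a^2-|\mu|^2=\eta_k^2$, one checks term by term that
$$\partial_\omega y-\ii\big(a+\tfrac12\la k,\omega\ra\big)y-\mu e^{\ii\la k,\theta\ra}\bar y=\sum_{|n|\le N/4,\ 2n\ne k}p_ne^{\ii\la n,\theta\ra}.$$
By admissibility, both divisors are at least $\gamma_1N^{-\tau}$ in modulus, so $|y|_h\le e^{CM}$. After translation by $y$, the forcing is $O_h(e^{-cN})$, apart from the term $p_{k/2}e^{\ii\la k,\theta\ra/2}$ when $k\in2\Z^d$. Since $CM\le N^{1/4}$ for large $N$, the theorem follows. \qed

\section{Growth of Sobolev norms via almost reducibility}\label{s4}

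By Lemma \ref{cq}, it is enough to estimate $G(t)$. Let $E$ be subcritical and $h<h_*$. For $\bB$ as in Theorem \ref{AR}, the map $\bP=\bB\bD_k$ conjugates $\bA$ to $\bS+O_0(e^{-cN})$. By (\ref{expb}), $\|e^{t\bS}\|\le Ce^{2N^{1/4}}(1+t)^2$. So Duhamel's formula gives
\begin{equation}\label{flow}
\mathbf\Phi^t(\theta)=\bP(\theta+\omega t)\,e^{t\bS}\,\bP(\theta)^{-1}+O_0(e^{-cN/2}),\qquad0\le t\le e^{cN/12}.
\end{equation}
To compare different scales, we normalize by setting $\tilde\bP=\bP\,\bP(0)^{-1}$.

\begin{Lemma}\label{comp}
Given $h\in(0,r]$ and $c>0$, there is $c'>0$ such that the following holds for large $N$. Let $|k|\le\sqrt N$, and assume $|\eta_l|\ge N^{-2\tau}e^{-r|l|}$ for $l\ne k$, $|l|\le N$. For $j=1,2$, let $\bB_j$ be transformations on $\T^d$ with $|\bB_j^{\pm1}|_h\le e^{\sqrt N}$, conjugating $\bA$ to models of index $k$ up to $O_0(e^{-cN})$. Then the maps $\bP_j=\bB_j\bD_k$ satisfy $|\tilde\bP_2-\tilde\bP_1|_{h/2}\le e^{-c'N}$.
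\end{Lemma}

\begin{proof}
We have $|\bP_j^{\pm1}|_h\le e^{C\sqrt N}$, and hence $\|\bS_j\|\le e^{C\sqrt N}$. The matrix $\bZ=\bP_1^{-1}\bP_2=\left(\begin{smallmatrix}Z&z\\0&1\end{smallmatrix}\right)$ satisfies $\partial_\omega\bZ=\bS_1\bZ-\bZ\bS_2+O_0(e^{-cN/2})$. The Fourier modes of $Z$ lie in $\Z^d$, and those of $z$ lie in $k/2+\Z^d$. For $n\ne0$, both
$$\ii\la n,\omega\ra\hat Z_n-S_1\hat Z_n+\hat Z_nS_2\qquad\text{and}\qquad(\ii\la n,\omega\ra-S_1)\hat z_n+\hat Z_n(\beta_2,\bar\beta_2)^T$$
are $O(e^{-cN/2})$. The operator acting on $\hat Z_n$ in the first expression has eigenvalues of moduli $|\la n,\omega\ra|$ and $2|\eta_{k\pm n}|$. The one acting on $\hat z_n$ has eigenvalues of moduli $|\eta_{k\pm2n}|$. For $0<|n|\le c_1N$ with $c_1$ small, Cramer's rule gives
$$\|\hat\bZ_n\|\le e^{-cN/2+C\sqrt N+C|n|}\le e^{-cN/4-h|n|}.$$
For $|n|>c_1N$ we use $\|\hat\bZ_n\|\le e^{C\sqrt N-h|n|}$. Hence $|\bZ-\bZ(0)|_{h/2}\le e^{-2c'N}$ for some $c'>0$. Finally, $\tilde\bP_2-\tilde\bP_1=\bP_1(\bZ-\bZ(0))\bP_2(0)^{-1}$.
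\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Assertion (1) follows from (\ref{duh}) and (\ref{uh}).

\smallskip\noindent\emph{Assertion (2).} Here $\eta_k=0$. Apply Theorem \ref{AR} to the pairs $(k,2^j)$. By Lemma \ref{comp}, the normalized maps converge on a strip. The linear block $P$ of the limit conjugates $A$ to a constant $S$ with $S^2=0$. Like $D_k$, it satisfies $P(\theta+2\pi e_j)=(-1)^{k_j}P(\theta)$.

Since $S$ is nilpotent and $\omega$ is Diophantine, an analytic translation removes the nonzero modes of the forcing $P^{-1}b$. With $v=[P^{-1}b]$, the mean being over $2\T^d$, we get
$$G(t)\asymp1+t\|S\|+t|v|+t^2|Sv| .$$
If $k\notin2\Z^d$, antiperiodicity forces $v=0$. If $k\in2\Z^d$, the continuous real-linear map $b\mapsto v$ is onto the plane $\{(\beta,\bar\beta)\}$. Indeed, any $Pv_0$ is then a uniform limit of trigonometric polynomials on $\T^d$. The exceptional subspace is $\{v=0\}$ if $S=0$, and $\{Sv=0\}$ otherwise.

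\smallskip
We turn to assertion (3), where no $\eta_k$ vanishes. For large $t$, choose an admissible $(k,N)$ with $12c^{-1}\log t\le N\le48c^{-1}\log t$.

\smallskip\noindent\emph{The exponent.} By (\ref{flow}) and (\ref{expb}),
$$G(t)\le t^{o(1)}\big(1+e^{-h|k|}t_k\big)\big(1+\mathbf 1_{k\in2\Z^d}\,e^{-h|k|/2}t_k\big).$$
If $\delta_1>\delta(2\rho)$, then $t_k\le Ce^{\delta_1|k|}$, so the first bracket is at most $Ct^{(1-h/\delta_1)_+}$. If $k$ is even and $\delta_2>\delta(\rho)$, then $t_k\le Ce^{\delta_2|k|/2}$, so the two brackets are at most $Ct^{(1-2h/\delta_2)_+}$ and $Ct^{(1-h/\delta_2)_+}$. When $\delta(2\rho)$ or $\delta(\rho)$ is infinite, we use $t_k\le t$ instead. Letting $h\uparrow h_*$, $\delta_1\downarrow\delta(2\rho)$ and $\delta_2\downarrow\delta(\rho)$ proves (\ref{expo}).

\smallskip\noindent\emph{The bound $o(t^2)$.} By (\ref{duh}) it suffices to show $|\Phi^t|_0=o(t)$, a bound which goes back to \cite{El} for small perturbations. Let $N_0=\min\{N,\max\{|k|^2,\bar N\}\}$, where $\bar N$ is a large constant. Let $P_0,S_0$ belong to $(k,N_0)$, and $P,S$ to $(k,N)$. Then
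$$|P_0|_0\le Ce^{\sqrt{|k|}},\qquad\|S_0\|\le|\eta_k|+Ce^{\sqrt{|k|}-h|k|}.$$
Put $K=P(0)^{-1}P_0(0)$. We claim that $PK$ and $K^{-1}SK$ obey the same two bounds.

This is clear if $N_0=N$. Otherwise, apply Lemma \ref{comp} along the scales $\min\{2^jN_0,N\}$. It gives $|PK-P_0|_{h/2}\le e^{-c'N_0/2}$. Comparing the two conjugated systems, we get $\|K^{-1}SK-S_0\|\le Ce^{-c''N_0}\le Ce^{-h|k|}$, which proves the claim.

The linear block of (\ref{flow}) is unchanged when $P,S$ are replaced by $PK,K^{-1}SK$. By (\ref{exp}),
$$|\Phi^t|_0\le Ce^{3\sqrt{|k|}}\big(1+e^{-h|k|}t_k\big)\le t^{o(1)}+Ct\sup_l\,e^{3\sqrt{|l|}-h|l|}\min\Big\{1,\frac1{t|\eta_l|}\Big\}=o(t).$$

\smallskip\noindent\emph{Recurrence.} There are admissible pairs with $N$ an arbitrarily large integer and $|\eta_k|\ge\gamma_1N^{-\tau}$. If the resonances are finite in number, take the last one. Otherwise take consecutive resonances $k,k'$ and $N=|k'|-1$, and use (\ref{rep}).

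Let $c_1=c/(12(d+2))$. By Dirichlet's theorem, there is a multiple $t$ of $N$ with $N\le t\le e^{cN/12}$ such that $(\omega t,\eta_kt)$ lies within $Ce^{-c_1N}$ of $4\pi\Z^{d+1}$. By Cauchy's estimate and (\ref{exp}), both $\bP(\omega t)-\bP(0)$ and $e^{t\bS}-I$ are $O(e^{-c_1N/2})$. Then (\ref{flow}) shows that $\mathbf\Phi^t(0)\to I$ along these times. This completes the proof of (\ref{osc}).

\smallskip\noindent\emph{Boundedness.} Let $\max\{\delta(\rho),\delta(2\rho)\}<\delta_0<h<h_*$. Then $|\eta_l|$ and $|\eta_{2l}|$ are at least $c_0e^{-\delta_0|l|}$ for all $l$. Compose $\bB$ with the map $\bH$ of Lemma \ref{diag}. We get $|(\bB\bH)^{\pm1}|_{h-\delta_0}\le Ce^{4N^{1/4}}$, and $\bB\bH$ conjugates $\bA$ to $\bR+O_0(e^{-cN/2})$.

Do this for admissible pairs with $N_j\in[8^j,4\cdot8^j]$, and apply Lemma \ref{comp} with index $0$. The normalized maps converge on a strip. The limit conjugates $\bA$ to a constant with the distinct eigenvalues $0,\pm\ii\rho$. Hence $G$ is bounded. \qed

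\subsection{Proof of Theorem \ref{thm2}}

(1) Suppose that $\Phi$ is not uniformly hyperbolic and that (\ref{hyp}) holds for $(N,h)$, with $h\ge r/2$, $\Lambda\le1$ and $N$ large. By (\ref{exp}), the flow $D_k(\theta+\omega t)e^{tS}D_k(\theta)^{-1}$ of the model in Proposition \ref{gauss} is bounded on the strip by $2+2|\mu|e^{h|k|}t\le e^{CM}(1+t)$. Duhamel's formula then gives $|\Phi^t|_{h-1/N}\le e^N$ for $0\le t\le e^{N/4}$. So (\ref{hyp}) holds for $(N^{10},h-1/N)$.

Fix a large $N\ge4/r$. If $\epsilon_*$ is small, then $\Lambda\le T^{-2}$, so (\ref{hyp}) holds for $(N,r)$. By induction it holds at the scales $N^{10^j}$ on the strip $r-2/N\ge r/2$. Thus $h_*\ge r/2$.

(2) Assume $\partial_E\CQ>0$, so that $\rho$ is nondecreasing. Let $E$ be a subcritical interior point and let $\eps$ be small. Take an admissible pair with $N\asymp\log(1/\eps)$ and $e^{-cN}\le\eps^3$. In the coordinates given by $P$, passing from $E$ to $E\pm\eps$ changes the angular velocity (\ref{ang}), with the sign $\pm$, by at least $c_0\eps e^{-2N^{1/4}}\ge2\eps^2$. Since $|a|\ge|\mu|$,
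\begin{equation}\label{low}
\rho(E+\eps)-\rho(E-\eps)\ge\varrho(a+\eps^2,\mu)-\varrho(a-\eps^2,\mu)\ge\eps^2 .
\end{equation}

Let $\mathcal E_n$ be the set of $E$ where the left side of (\ref{low}) is at least $\eps^2$ for all $\eps<1/n$. If $I$ is a short interval, every point of $\mathcal E_n\cap\rho^{-1}(I)$ lies within $2|I|^{1/2}$ of an endpoint of the interval $\rho^{-1}(I)$. So $\mathcal E_n\cap\rho^{-1}(X)$ has dimension zero whenever $X$ does.

By Theorem \ref{thm1} and $\delta(\rho)\le2\delta(2\rho)$, unbounded solutions require $2\rho\in\la\Z^d,\omega\ra$ or $\delta(2\rho)>0$. These values of $\rho$ form a set of dimension zero, because $\sum_ke^{-\alpha|k|}<\infty$ for all $\alpha>0$. \qed

\section{Proof of Theorem \ref{thm3}}\label{s5}

We begin with the part of Kotani's theory \cite{Ko} that we need. Consider $A_z=A_0+zJ$ for $z=E+\ii\eps$ with $\eps>0$. Along a solution $X$, the form $F=|X_1|^2-|X_2|^2$ satisfies
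\begin{equation}\label{F}
F'=-2\eps|X|^2 .
\end{equation}
So the system is uniformly hyperbolic. Its stable and unstable lines are spanned by $(1,f_+)$ and $(f_-,1)$, where $f_\pm(z,\theta)$ are holomorphic in $z$ and $|f_\pm|<1$.

The function $L$ is subharmonic on $\C$. In the upper half-plane it is harmonic, with $0\le L-\eps\le\Lambda$. By subharmonicity, its vertical boundary limits equal $L(E)$. Identity (\ref{F}) and first-order perturbation theory give
$$\frac L\eps=\Big[\frac{1+|f_\pm|^2}{1-|f_\pm|^2}\Big],\qquad\partial_\eps L=\Re\Big[\frac{1+f_+f_-}{1-f_+f_-}\Big].$$
Expanding in series, $L/\eps-\partial_\eps L=\sum_{n\ge1}[\,|f_+^n-\bar f_-^n|^2]$. The positive harmonic function $\partial_\eps L$ has a finite limit at a.e.\ $E$. Hence the left side tends to $0$ a.e.\ on $\mathcal Z=\{E\in\R:L(E)=0\}$. Therefore, for a.e.\ $\theta$,
\begin{equation}\label{refl}
f_+(E+\ii0,\theta)=\overline{f_-(E+\ii0,\theta)}\qquad\text{for a.e. }E\in\mathcal Z .
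\end{equation}

\smallskip\noindent\emph{Assertion (1).} Let $\ell_t(z)=t^{-1}\log\|\Phi_z^t(0)\|$. The function $\ell_t-\Im z$ is subharmonic and bounded above in the upper half-plane. By Poisson's formula and (\ref{uh}),
$$\int_\R\frac{L-\ell_t}{\pi(1+E^2)}\,dE\le L(\ii)-\ell_t(\ii)\le\frac Ct .$$
Proposition \ref{boot} with $\alpha=1$ gives $\ell_t\le L+Ct^{\vartheta-1}$ uniformly on $\R$. Thus $\int|L-\ell_t|(1+E^2)^{-1}dE\le Ct^{\vartheta-1}$, and $\ell_t\to L$ a.e.\ along $t=n^{2/(1-\vartheta)}$. Since $t\ell_t$ is Lipschitz in $t$, the full limit exists. We conclude by (\ref{duh}).

\smallskip\noindent\emph{Assertion (2).} Let $E$ be a density point of $\mathcal Z$. For $|\zeta|=1$, the function
$$g=\frac{1+\zeta f_+}{1-\zeta f_+}+\frac{1+\bar\zeta f_-}{1-\bar\zeta f_-}$$
has positive real part. By (\ref{refl}), $\arg g=0$ a.e.\ on $\mathcal Z$. So $|\arg g|$ is at most $\pi/2$ times the harmonic measure of $\R\setminus\mathcal Z$, which tends to $0$ nontangentially at $E$. The gradient estimate for harmonic functions gives $|\partial_z\log g(E+\ii\eps)|=o(1/\eps)$, uniformly in $\zeta$ and a.e.\ $\theta$. We integrate in $\eps$, choose $\zeta$ with $\zeta f_+\ge0$, and use continuity in $\theta$. This gives
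$$K:=\sup_\theta\frac{1+|f_+(E+\ii\eps,\theta)|}{1-|f_+(E+\ii\eps,\theta)|}=\eps^{-o(1)}.$$

Let $X$ be a stable solution at $E+\ii\eps$ with $F(0)=1$. Then $|X|^2\le KF$, and (\ref{F}) gives $\frac12\le F\le1$ for $0\le t\le\eps^{-1/2}$. On this interval, $Y=\left(\begin{smallmatrix}X_1&\bar X_2\\X_2&\bar X_1\end{smallmatrix}\right)$ satisfies $\|Y^{\pm1}\|\le C\sqrt K$ and $Y'=A_EY+O(\eps\sqrt K)$. Gronwall's lemma applied to $Y^{-1}\Phi_E^t$ gives $|\Phi_E^t|_0\le CK$. Taking $\eps=t^{-2}$, we obtain $|\Phi_E^t|_0=t^{o(1)}$. This settles the case $b=0$.

For general $b$, fix $\alpha>0$. Let $\mathcal Z_n$ be the set of $|E|\le n$ with $|\Phi_E^t|_0\le n(1+t)^\alpha$ for all $t\ge0$. These sets cover almost all of $\mathcal Z$. Write $\Phi_E=\Phi_E^v(0)$. For a measurable $t(E)\in[0,T]$, consider
$$\mathcal Tf(E)=\int_0^{t(E)}\Phi_E^*f(v)\,dv,\qquad\mathcal T:L^2(0,T)\to L^2(\mathcal Z_n).$$
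Since $\partial_v(\Phi_E^*J\Phi_{E'})=(E-E')\Phi_E^*\Phi_{E'}$, the kernel of $\mathcal{TT}^*$ is at most $CT^{2\alpha}\min\{T,|E-E'|^{-1}\}$. Schur's test gives $\|\mathcal T\|^2\le CT^{3\alpha}$. As $\Phi_E^{-1}=J^{-1}\Phi_E^*J$, it follows that
$$\int_{\mathcal Z_n}\sup_{t\le T}\Big|\int_0^t\Phi_E^{-1}b(\omega v)\,dv\Big|^2dE\le CT^{1+3\alpha}.$$
Borel--Cantelli along dyadic $T$ and Duhamel's formula give $G(t)=O(t^{1/2+3\alpha})$ a.e.\ on $\mathcal Z_n$.

\smallskip\noindent\emph{Assertion (3).} By Theorem \ref{thm2}(2), it suffices to show that a.e.\ $E\in\mathcal Z$ is subcritical. A shift of $\theta$ by a small complex multiple of $\omega$ changes $\Phi^t$ by bounded factors. This settles $d=1$. For $d=2$, it reduces the question to the analytic cocycle $x\mapsto\Phi_E^{t_0}(x,0)$, $t_0=2\pi/|\omega_2|$, over an irrational rotation. We identify ${\rm SU}(1,1)$ with ${\rm SL}(2,\R)$ and use two known results.
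\begin{itemize}
\item \cite[Theorem 1.7]{AK}: in a monotonic family of cocycles, $C^{2+\epsilon}$ in the parameter, almost every cocycle with zero Lyapunov exponent is $L^2$-conjugate to rotations.
\item \cite[Lemma 1.4]{AFK}: for each irrational frequency there is a set $\mathcal P$ of full measure with the following property. An analytic cocycle that is homotopic to a constant, is $L^2$-conjugate to rotations, and has fibered rotation number in $\mathcal P$ is analytically conjugate to rotations.
\end{itemize}
Our cocycles are homotopic to a constant, with fibered rotation number $t_0\rho/2\pi$ modulo $1$. The family is monotonic, since (\ref{ang}) gives
$$\partial_E\varphi(t)=\int_0^t\frac{|w(v)|^2}{|w(t)|^2}\,dv\ge\int_0^t\|\Phi^{t-v}(\theta+\omega v)\|^{-2}dv .$$
By the first result, $\sup_t[\log\|\Phi_E^t\|]<\infty$ for a.e.\ $E\in\mathcal Z$. Jensen's inequality then gives $[\partial_E\varphi(t)]\ge c(E)t$ with $c(E)>0$. Integrating in $E$, we find $d\rho\ge c(E)\mathbf 1_{\mathcal Z}\,dE$. So preimages under $\rho$ of null sets meet $\mathcal Z$ in null sets, and the second result applies at a.e.\ $E\in\mathcal Z$.

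The angle of the resulting rotations is a real-analytic periodic function. The Birkhoff sums of its imaginary part are $o(n)$, uniformly on a thin strip. Hence $E$ is subcritical. \qed

\section{Proof of Theorem \ref{thm4}}\label{s6}

We use an affine version of the fibered Anosov--Katok construction of \cite{KXZ,LZZ2}. Set
$$T_k=\frac\pi{2|\eta_k|},\qquad\Gamma_k=\Big(1+\frac{e^{-r|k|}}{|\eta_k|}\Big)\Big(1+\mathbf 1_{k\in2\Z^d}\frac{e^{-r|k|/2}}{|\eta_k|}\Big).$$
Given an infinite set $\mathcal K\subset\Z^d$, we construct $\bA$ arbitrarily close to $\bR$ in $|\cdot|_r$, with rotation number $\rho$ and $h_*=r$, such that
\begin{equation}\label{peak}
G(T_k)\ge\Gamma_k/|k|\qquad\text{for infinitely many }k\in\mathcal K .
\end{equation}

Start from $\bA_1=\bR$. Suppose that $\bA_j$ is conjugated to $\bR$ by an entire transformation $\bB_j$ of degree zero. Its flow is bounded on the strip, so $|\Phi^{v_j}|_r<e^{v_j/j}$ for some $v_j\ge j$. For $0<\eps_j<1$ and $k\in\mathcal K$, let $\mathbf N$ be the model of index $k$ with
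$$\mu=\eps_je^{-r|k|},\qquad\beta=\mathbf 1_{k\in2\Z^d}\,\eps_je^{-r|k|/2}.$$
Then $|\mathbf N-\bR|_r\le C\eps_j$ uniformly in $k$. Put $\bA_{j+1}=\bA_j+\bB_j(\mathbf N-\bR)\bB_j^{-1}$. This system is conjugated to $\mathbf N$ by $\bB_j$, and hence to $\bR$ by Lemma \ref{diag}.

By (\ref{exp}), the linear block of $e^{T_k\bS}$ is $S/|\eta_k|$, and its translation has first component $\beta(|\eta_k|+\mu+\ii a)/\eta_k^2$. So $\bA_{j+1}$ satisfies $G(T_k)\ge c_j\eps_j^2\Gamma_k$, with $c_j>0$ independent of $k$. We choose $\eps_j$ first, and then $k=k_j$ with $|k_j|>j+(c_j\eps_j^2)^{-1}$.

Each stage imposes two strict inequalities at finite times, and these are open conditions. If $\eps_j$ decreases fast enough, then $\bA_j$ converges and all of them persist in the limit. This gives (\ref{peak}) and $h_*=r$. The rotation number is $\rho$ by continuity.

If $\sigma(\rho,r)=0$, equality in (\ref{expo}) is automatic. Otherwise, choose $\mathcal K$ according to which entry realizes the maximum in $\sigma$. Take either a sequence with $-\log|\eta_k|/|k|\to\delta(2\rho)$, or a sequence of even $k$ with $-\log|\eta_k|/|k|\to\delta(\rho)/2$. Along it, $\log|k|=o(\log T_k)$ and $\liminf\log\Gamma_k/\log T_k\ge\sigma(\rho,r)$. So (\ref{peak}) gives equality in (\ref{expo}).

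Finally, let $d\ge2$ and $f(t)=o(t^2)$. Choose $R_k\ge|k|$ such that $f(t)\le e^{-2r|k|}t^2$ for $t\ge R_k$. Since $\la\Z^d,\omega\ra$ is dense, the $\rho$ for which $|\eta_k|<1/R_k$ for infinitely many even $k$ form a residual set. Let $\mathcal K$ consist of these $k$. Then (\ref{peak}) gives $G(T_k)/f(T_k)\ge ce^{r|k|/2}/|k|\to\infty$ along a subsequence. Lemma \ref{cq} finishes the proof. \qed

\end{document}
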